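\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GSp}{GSp}\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Q}{\mathbb{Q}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\LL}{\mathcal{L}}\newcommand{\HH}{\mathcal{H}}
\newcommand{\rb}{\bar{\rho}}\newcommand{\ep}{\epsilon}\newcommand{\m}{\mathfrak{m}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
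\newtheorem{lem}[thm]{Lemma}
\newtheorem*{intro}{Theorem}
\newtheorem*{introconj}{Conjecture}
\newtheorem*{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Serre's conjecture over imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}

Let $p\geq 11$ be a prime and $K\neq\Q(\sqrt{-p})$ an imaginary quadratic field. We prove that a representation $\rb:G_K\to\GL_2(\bar\F_p)$ is modular if its image contains $\SL_2(\F_p)$ and its determinant extends to $G_\Q$. There is no local hypothesis and no bound on the field of coefficients. We first prove that the induction of $\rb$ to $G_\Q$ is automorphic, by descending along a non-solvable extension. A parity argument then forces $\rb$ to appear in the boundary cohomology of the Shimura variety of $U(2,2)$.

\section*{Introduction}

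Let $K$ be an imaginary quadratic field. To a compact open subgroup $U$ of $\GL_2(\A_{K,f})$ one attaches the Bianchi manifold $Y_U=\GL_2(K)\backslash(\mathbb{H}^3\times\GL_2(\A_{K,f})/U)$. Call a representation $\rb:G_K\to\GL_2(\bar\F_p)$ \emph{modular} if there is a Hecke eigenclass in $H^1(Y_U,\bar\F_p)$, for some $U$, such that $\rb(\Frob_v)$ has characteristic polynomial $X^2-T_vX+q_vS_v$ for almost all $v$. The following analogue of Serre's conjecture is usually traced to Figueiredo \cite{Fi}.

\begin{introconj}
Every continuous irreducible representation $\rb:G_K\to\GL_2(\bar\F_p)$ is modular.
\end{introconj}

Over $\Q$, Ellenberg \cite{El} treated representations into $\GL_2(\F_9)$, under local conditions, by finding points over solvable extensions on a twisted Hilbert modular surface. He observed that such points are unlikely to be available for larger coefficient fields. Khare and Wintenberger \cite{KW} later proved the conjecture over $\Q$ by an induction whose base cases depend on the field; see \cite{DP2} for recent work over $\Q(\sqrt{13})$.

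Over $K$ there is a further difficulty. An eigenclass mod $p$ need not lift to characteristic zero, and $\rb$ is not expected to have a geometric lift in general. Scholze \cite{Sch} attached Galois representations to all eigenclasses. In the other direction, there are results over $\F_2$, $\F_3$ and $\F_5$ \cite{AKT}, results for the torsion of elliptic curves \cite{CN,OAI}, and results over an unspecified extension of $K$ \cite{ACC}. All of these proceed by producing an automorphic form in characteristic zero. We prove the following.

\begin{intro}
Let $p\geq 11$, let $K\neq\Q(\sqrt{-p})$ be an imaginary quadratic field, and let $\rb:G_K\to\GL_2(\bar\F_p)$ be a continuous representation such that
\begin{itemize}
\item the image of $\rb$ contains a conjugate of $\SL_2(\F_p)$;
\item $\det\rb$ extends to a character of $G_\Q$ (for example, it is trivial or cyclotomic).
\end{itemize}
Then $\rb$ is modular.
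\end{intro}

\begin{introcor}
Let $p\geq 11$. An even representation $G_\Q\to\GL_2(\bar\F_p)$ whose image contains $\SL_2(\F_p)$ becomes modular over every imaginary quadratic field other than $\Q(\sqrt{-p})$.
\end{introcor}

Among irreducible representations, the first hypothesis excludes only those with projective image dihedral, $A_4$, $S_4$ or $A_5$. The second hypothesis is essential to our method. We do not determine the optimal level or weight.

The proof has two halves. In Sections 1--3 we show that a potentially automorphic representation of $G_\Q$ is automorphic, so that solvable points are no longer needed. This rests on a base change theorem and a converse theorem. The base change theorem follows Dieulefait's strategy of chains of congruences \cite{Di,DP}, with a version of the good dihedral primes of \cite{KW}. The chains exist because a certain Hecke algebra has connected spectrum, for a reason like the one in \cite[II.10]{Ma}. The converse theorem begins with the Whittaker series of \cite{CPS}, and uses the integrals of Gelbart and Piatetski-Shapiro \cite{GPS}.

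In Sections 4 and 5 we apply this to symplectic lifts of $\Ind_K^\Q\rb$, in the spirit of \cite{HST}. It follows that a twist of $\rb\oplus\rb^c$ occurs in the cohomology of $U(2,2)$. If $\rb$ were not modular, this part of the cohomology would receive nothing from the boundary, and so would be integrally self-dual. We spread it out by Taylor--Wiles patching and study it along the divisor where the Galois representation is reducible, as in Ribet's method \cite{BC}. There we find two maps which are transposes of each other, and exactly one of which is an isomorphism. This is absurd.

We use Mok's classification for quasi-split unitary groups \cite{Mok}. The results on which it was conditional are supplied by the preprints \cite{AGI,HD}.

\section*{Notation}

We write $G_F$ for an absolute Galois group, $c$ for complex conjugation, $\Frob_v$ for geometric Frobenius, and $\ep$ for the cyclotomic character, of Hodge--Tate weight $-1$. The adeles of $\Q$ are $\A$.

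We use the terms \emph{automorphic}, \emph{ordinary} and \emph{potentially diagonalizable}, and the relation $\sim$ (lying on a common component of a local lifting ring), as in \cite{BLGGT}. RACSDC means regular algebraic, conjugate self-dual and cuspidal. Such a representation $\Pi$ is tempered, and its Galois representations $r(\Pi)$ satisfy local-global compatibility \cite{Ca}. Automorphy is unaffected by a solvable CM or totally real base change which preserves irreducibility \cite[Lemma 2.2.2]{BLGGT}.

\section{Descent of potentially automorphic representations}

Let $E$ be a totally real field. Let $d>3$ be a prime, congruent to $3$ mod $4$ and unramified in $E$, and put $k=\Q(\sqrt{-d})$. Let $N=2m+1\geq 11$ be a prime.

\begin{defn}
Let $q$ and $t$ be primes such that $q$ has order $N$ modulo $t$. A representation of $\GL_N(\Q_q)$ has \emph{type $t$} if its parameter is induced from a character of the unramified extension of degree $N$ which has order $t$ on inertia.
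\end{defn}

Such a parameter is irreducible modulo every prime other than $q$ and $t$. Since $N$ is odd, it is not a twist of its dual. Fix a prime $q_0$ which splits completely in $kE$, and a prime $t_0$ modulo which $q_0$ has order $N$. Let $\mathcal F$ be the set of RACSDC representations of $\GL_N(\A_k)$ which have type $t_0$ above $q_0$.

\begin{prop}\label{pr:bc}
If $\Pi\in\mathcal F$, then $r(\Pi)|G_{kE}$ is automorphic.
\end{prop}

\begin{prop}\label{pr:conv}
Let $\pi=\otimes\pi_v$ be an irreducible admissible representation of $\GL_m(\A_k)$ with every $\pi_v$ tempered. Suppose that, for all $\Pi\in\mathcal F$, the completed $L$-functions $L(s,\Pi\times\pi)$ and $L(s,\Pi^\vee\times\pi^\vee)$ are entire, are bounded in vertical strips, and satisfy the usual functional equation. Then $\pi$ agrees at almost all places with an isobaric sum of unitary cuspidal representations.
\end{prop}

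These are proved in the next two sections. We need them for the following consequence.

\begin{thm}\label{th:desc}
Let $r:G_\Q\to\GL_n(\bar\Q_p)$ be continuous. Suppose that $r|G_E$ is irreducible and automorphic for some totally real Galois extension $E/\Q$. Then $r$ is automorphic.
\end{thm}

\begin{proof}
Choose $d\neq p$ at which $r$ is unramified, so that $r|G_{kE}$ is irreducible. We normalize all parameters to be unitary. By Brauer's theorem, $1=\sum n_j\Ind_{kE_j}^k\chi_j$, where $E/E_j$ is solvable and $\chi_j$ is a character of $\Gal(E/E_j)$. By solvable descent, $r|G_{kE_j}\otimes\chi_j$ corresponds to a cuspidal representation $\pi_j$.

Fix $j$. Induce the local parameters of $\pi_j$ to $k$, and add trivial characters until the rank $m$ is such that $2m+1\geq 11$ is prime. Call the resulting admissible representation $\pi$. By Proposition~\ref{pr:bc}, each $\Pi\in\mathcal F$ has a cuspidal base change $\Pi_j$ to $kE_j$. Then $L(s,\Pi\times\pi)$ is the product of $L(s,\Pi_j\times\pi_j)$ and a power of $L(s,\Pi)$. As $N>n$, Proposition~\ref{pr:conv} applies.

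Hence $r|G_k$ agrees almost everywhere with a virtual sum $\sum a_i\tau_i$ of distinct unitary cuspidal representations. The partial $L$-function of $(r\otimes r^\vee)|G_k$ therefore has a pole of order $\sum a_i^2$ at $s=1$. Computed from Brauer's formula, the same order is $\sum n_j\dim\Hom_{G_{kE_j}}(r,r\otimes\chi_j)=1$. So $r|G_k$ agrees almost everywhere with a single cuspidal representation $\tau$.

Finally, twist by a Hecke character which is highly ramified at the bad places and equals $(z/|z|)^a$ at infinity, with $a$ large. Compare the functional equation for $\tau$ with the one for $r|G_k$ given by Brauer's formula. The two archimedean $\gamma$-factors must have the same zeros and poles, and these determine the infinitesimal character of $\tau_\infty$. Thus $\tau$ is regular algebraic, and quadratic descent completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{pr:bc}}

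\subsection{Lifting theorems}

In the next statement, $F$ is an imaginary CM field whose only roots of unity are $\pm1$. All representations of $G_F$ are $\ell$-adic of dimension $N$, de Rham with regular weights, unramified almost everywhere, and satisfy $r^c\cong r^\vee\ep^{1-N}$. Call $\bar r$ \emph{ample} if $\ell>2N+2$ and $\bar r|G_{F(\zeta_\ell)}$ is irreducible.

\begin{thm}\label{th:lift}
Suppose that $r$ is automorphic and $\bar r\cong\bar r'$. Then $r'$ is automorphic in each of the following cases.
\begin{itemize}
\item[(a)] $\bar r$ is ample, and $r,r'$ are potentially diagonalizable above $\ell$.
\item[(b)] $\bar r$ is ample, $r,r'$ are potentially crystalline above $\ell$, and $r\sim r'$ at every finite place.
\item[(c)] $r$ comes from an ordinary automorphic representation, $r'$ is ordinary, and $\bar r(G_{F(\zeta_\ell)})$ has a normal subgroup $\SL_N(s)$ or $\SU_N(s)$, where $s$ is a sufficiently large power of $\ell$.
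\end{itemize}
Moreover:
\begin{itemize}
\item[(d)] Let $r$ be as in (a). Let $T$ be a finite set of places of $F^+$, all split in $F$, containing those above $\ell$ and those where $\bar r$ ramifies. Choose a local lift of $\bar r$ at one place above each member of $T$, potentially diagonalizable with regular weights if the place divides $\ell$. Then $\bar r$ has an automorphic lift, unramified outside $T$, which is related by $\sim$ to each chosen lift.
\end{itemize}
\end{thm}

\begin{proof}
Parts (a), (b) and (d) are Theorems 4.2.1, 2.3.1 and 4.4.1 of \cite{BLGGT}. In (c), the group contains regular semisimple elements, and its semisimple elements span the matrix algebra. Its $H^1$ with coefficients in $\bar\F_\ell$, $\mathfrak{gl}_N$ or $\mathfrak{pgl}_N$ vanishes for large $s$, by comparison with the algebraic group \cite{CPSK,Av}. So it is adequate, and (c) is \cite[Theorem 9.1]{Th12} with \cite[Corollary 7.3]{Th17} for odd $\ell$, and \cite[Theorem 5.7.14]{BCGP} for $\ell=2$. The extra condition at infinity for $\ell=2$ concerns only even $N$.
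\end{proof}

\begin{lem}\label{le:tame}
There is a nonzero $\mathcal P\in\Z[X_0,\dots,X_{N-1}]$, invariant under translation by $(1,\dots,1)$, with the following property. Let $\chi$ be the $(\sum\mu_iq^i)$-th power of a fundamental character of level $N$, where $0\leq\mu_i<q$ and $q\nmid\mathcal P(\mu)$. Let $r,r':G_{\Q_q}\to\GL_N(\bar\Z_q)$ be potentially crystalline with Hodge--Tate weights $0,\dots,N-1$, inertial type $\bigoplus\chi^{q^i}$, and the same reduction. Then $r\sim r'$ over a finite extension of $\Q_q$.
\end{lem}

\begin{proof}
Let $R$ be the lifting ring of $\bar r^{ss}$ with these weights and this type. We use two assertions of \cite[Theorem 7.3.2]{LLHLM}, each valid when a suitable nonzero polynomial does not vanish at $\mu$ modulo $q$. First, up to formal variables, $R$ is a completed local ring of a local model, and these models are fibres of one family of finite type over $\Z$. Second, $R$ is a domain or zero. The polynomial for the second assertion depends on the ramification index of the coefficient field.

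By the first assertion, the multiplicity of the special fibre of $R$ is bounded in terms of $N$. So is the number of geometric components of the generic fibre. These components are therefore defined over a coefficient field of bounded ramification, and one polynomial ensures that there is at most one of them. Twisting translates $\mu$ by multiples of $(1,\dots,1)$, so we may replace this polynomial by its leading coefficient in that direction (times a constant excluding small $q$).

Both $r$ and $r'$ contain $\bar\Z_q$-lattices with reduction $\bar r^{ss}$, and these are now related by $\sim$. Two lattices in the same representation are related by $\sim$ over a finite extension \cite[proof of Lemma 1.4.1]{BLGGT}, and $\sim$ is transitive for potentially crystalline representations.
\end{proof}

If $g$ has order $N$ modulo $t$ and $\sum c_ig^i\equiv0\pmod t$, then $t$ divides the norm of $\sum c_i\zeta_N^i$. Hence
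\begin{equation}\label{eq:norel}
\text{for bounded $c_0,\dots,c_{N-1}\in\Z$ and large $t$, this congruence forces all $c_i$ to be equal.}
\end{equation}

\begin{lem}\label{le:digits}
Let $t$ be a large prime and let $g$ have order $N$ modulo $t$. For all large primes $q\equiv g\pmod t$, some character $\chi$ of order $t$ satisfies the hypothesis of Lemma~\ref{le:tame}.
\end{lem}

\begin{proof}
Let $b_i\in(0,t)$ be the residue of $ag^i$. The base $q$ digits of $a(q^N-1)/t$ are, in a fixed order, the numbers $(qb_i-b_{i+1})/t\equiv-b_{i+1}/t\pmod q$. So it suffices to choose $a$ such that $\mathcal P$ is nonzero at the corresponding rational point. By \eqref{eq:norel}, as $t$ grows the points $(b_i/t)_i$ become dense in the torus $\sum x_i=0$ of $(\R/\Z)^N$. A nonzero polynomial invariant under translation by $(1,\dots,1)$ cannot vanish on an open piece of this torus.
\end{proof}

\begin{lem}\label{le:group}
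Let $t\neq\ell$ be a large prime. Let $\Delta\subset\GL_N(\bar\F_\ell)$ be a finite irreducible group which is not monomial. Suppose it contains an element $\tau$ with eigenvalues $\zeta_t^{g^i}$, where $g$ has order $N$ modulo $t$. Then $\Delta$ has a normal subgroup conjugate to $\SL_N(s)$ or $\SU_N(s)$, and $s\to\infty$ with $t$.
\end{lem}

\begin{proof}
As $N$ is prime, every normal subgroup of $\Delta$ is scalar or irreducible. By \cite[Theorem 0.2]{LP}, $\Delta$ then has a normal subgroup of bounded index which, modulo scalars, is a product of simple groups of Lie type in characteristic $\ell$. This subgroup contains $\tau$. Since $N$ is prime there is just one factor, and by Steinberg's theorems it acts through a Frobenius twist of a restricted representation of a simple algebraic group. There are finitely many possibilities for the weights of this representation. If the rank were less than $N-1$, the weights would satisfy a nontrivial relation with bounded coefficients of sum zero, contrary to \eqref{eq:norel}. So the algebraic group is $\SL_N$. Finally, $t$ divides the order of the finite simple group.
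\end{proof}

Call a RACSDC representation $\Pi$ of $\GL_N$ \emph{full} if it has a Steinberg component and the Zariski closure of the image of $r(\Pi)$ contains $\SL_N$. (Steinberg will always mean an unramified twist of Steinberg.) A Steinberg component makes $r(\Pi)$ irreducible on every open subgroup. As the formal character of a compatible system does not depend on $\ell$, neither does fullness. If $\Pi$ is full, then for a set of primes $\ell$ of density one the residual images contain $\SL_N(s)$ or $\SU_N(s)$, with $s$ a power of $\ell$ \cite[Theorem 3.17]{La}. Call such primes \emph{maximal} for $\Pi$. Conversely, if $\Pi$ has a Steinberg component and such a residual image at one large prime, then $\Pi$ is full, since $\ad^0$ is irreducible.

\subsection{Auxiliary primes}

By a \emph{tower} we mean a CM field obtained from $k$ by successive cyclic extensions of prime degree of the real subfield. By the Grunwald--Wang theorem, a tower can be extended so that its completions at finitely many places are as large as we like, while finitely many other places split. We take each step to be tamely ramified above two primes which were unramified in $E$ and in the earlier steps.

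Let $\Q_\infty$ be the cyclotomic $\hat\Z$-extension. For a tower $F$, the only roots of unity in $FE\Q_\infty$ are $\pm1$. Indeed, $kE\Q_\infty$ is ramified over its real subfield at $d$, and its tame ramification index at $d$ is $2<d-1$. No later step can be generated by a root of unity of prime power order, because it ramifies above two primes.

Call a RACSDC representation $\Pi$ of $\GL_N(\A_F)$ \emph{good} if $r(\Pi)|G_{FE}$ is automorphic. This property is independent of $\ell$ and invariant under $\mathrm{Aut}(\C)$. Let $\Pi_1\in\mathcal F$. There is a good $\Pi_2\in\mathcal F$: induce a suitable conjugate self-dual character from a cyclic CM extension of degree $N$ in which the places above $q_0$ are inert. We now modify $\Pi_1$ and $\Pi_2$ simultaneously, by solvable base change and by Theorem~\ref{th:lift}(d). By Theorem~\ref{th:lift}(a), applied over the compositum with $E$, no modification changes whether $\Pi_i$ is good.

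\emph{Step 1.} Take a large prime $\ell_1\not\equiv1\pmod N$. The $\ell_1$-adic representations are Fontaine--Laffaille, hence potentially diagonalizable. They are ample over any field in which $q_0$ splits completely. Pass to a tower in which $q_0$ splits completely, and in which the places above $\ell_1$, above the other bad primes, and above one further prime are split over the real subfield, with $\bar r(\Pi_i)$ and $\bar\ep$ locally trivial there. By (d), we may make $\Pi_i$ of weight zero with a Steinberg component, keeping its type at $q_0$. A connected irreducible subgroup of $\SL_N$ containing a regular unipotent element is $\SL_N$ or preserves a bilinear form. The type at $q_0$ excludes the second case, so $\Pi_i$ is now full.

\emph{Step 2.} Take a large prime $\ell_2$, split in $k$ and maximal for both $\Pi_i$, and let $\bar r_i$ be the residual representations. Let $S_0$ consist of the primes up to $N^2$, those ramified in $E$, the tower or the $\Pi_i$, and the primes other than $\ell_2$ dividing the order of the image of $\bar r_1\oplus\bar r_2\oplus\bar\ep$. Extend the tower, keeping $\ell_2$ unramified, so that the places above $S_0$ split over the real subfield and $\bar r_1\oplus\bar r_2\oplus\bar\ep$ is trivial at them. Let $S$ be the union of $S_0$ and the newly ramified primes.

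Let $F$ be the compositum of this tower with a large layer of the cyclotomic $\prod_{\ell\in S_0}\Z_\ell$-extension. Then $FE$ is unramified outside $S$. Every place $v$ above $S$ is split over $F^+$, has $q_v\equiv1\pmod{\ell_2}$, and has $\bar r_i$ unramified with unipotent Frobenius. Such a local representation has a Steinberg lift. By (d), we may assume that $\Pi_i$ has weight zero, is Steinberg at all places above $S$, and is unramified elsewhere.

\emph{Step 3.} Choose a finite set $\mathcal W$ of places of $F^+$, prime to $S$ and split in $F$, which generate the class group of the norm one torus of $F/F^+$. Consider the monic polynomials of degree $N$ with coefficients in $w^{-N}\OO_F$, for some $w\in\mathcal W$, whose roots have absolute value $1$ in every complex embedding. There are finitely many. Let $L/\Q$ be a finite Galois extension containing their roots, and also containing, for each $\ell\in S$, all extensions of $FE(\zeta_\ell)$ of degree at most $N$ unramified outside $S$.

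Take a large prime $t_1\equiv1\pmod{N^2}$, split in $k$ and maximal for both $\Pi_i$, and now let $\bar r_i$ be the reductions at $t_1$. By Goursat's lemma, the joint projective image of $G_{L(\zeta_{t_1})}$ contains either the product of the two simple groups or the graph of an isomorphism between them. In the joint projective image of $G_L$, all $N$-th powers lie in that subgroup. So there is a $\sigma\in G_L$ such that $\bar\ep(\sigma)$ has order $N$ and each $\bar r_i(\sigma)$ is conjugate to a scalar multiple of an $N$-cycle. Choose a large prime $q_1$ with Frobenius $\sigma$. At a place $\mathfrak q_1$ above it, each $\bar r_i$ has a lift of type $t_1$, whose inertial character $\chi_1$ we take from Lemma~\ref{le:digits}. By (d), we may give $\Pi_i$ this inertial type at $\mathfrak q_1$, keeping the other local conditions. Repeat this with larger primes $t_2,q_2$ to obtain $\mathfrak q_2$ and $\chi_2$.

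Let $\mathcal S$ be the set of RACSDC representations of $\GL_N(\A_F)$ of weight zero which are Steinberg above $S$, have the inertial type given by $\chi_j$ at $\mathfrak q_j$, and are unramified away from $S$, $\mathfrak q_j$ and $\mathfrak q_j^c$. Then $\Pi_1,\Pi_2\in\mathcal S$.

\begin{lem}\label{le:cong}
If $\Pi,\Pi'\in\mathcal S$ have isomorphic residual representations in some characteristic $\ell$, and $\Pi$ is good, then so is $\Pi'$.
\end{lem}

\begin{proof}
Suppose $\ell\in S$. Both representations are ordinary, being Steinberg above $\ell$ and of weight zero \cite[\S5]{Ge}. The representation $\bar r|G_{FE(\zeta_\ell)}$ is irreducible on a decomposition group above $\mathfrak q_1$. If it were monomial, it would be induced from an extension of degree $N$. This extension is unramified outside $S$, since $t_1,t_2>N$, so it lies in $L$. That is impossible, as $q_1$ splits in $L$. So Lemma~\ref{le:group} and Theorem~\ref{th:lift}(c) apply.

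Suppose $\ell\notin S$. One of $\mathfrak q_1,\mathfrak q_2$ shows that $\bar r|G_{FE}$ is irreducible. If it were not ample, it would be isomorphic to its twist by $\bar\ep^{(\ell-1)/N}$. Since $F^+\neq\Q$, it is Fontaine--Laffaille at some place above $\ell$, with tame inertia weights in $[0,N-1]$. As $\ell>N^2$, this rules out such a twist. If $\ell\neq q_1,q_2$, Theorem~\ref{th:lift}(a) now applies.

If $\ell=q_j$, use Theorem~\ref{th:lift}(b) after a solvable base change. The relation $\sim$ holds above $\mathfrak q_j$ by Lemma~\ref{le:tame}, and at the other places above $\ell$ by Fontaine--Laffaille theory. It holds above $S$ because the Steinberg lifting ring of the trivial representation is geometrically irreducible \cite[Proposition 3.1]{Tay}. Elsewhere both representations are potentially unramified.
\end{proof}

\subsection{Connectedness}

Since $N$ is odd, there is a unitary group $G/F^+$, attached to a division algebra of degree $N$ over $F$, which is compact at infinity, is the unit group of a division algebra at the places above $S$ and below $\mathfrak q_1,\mathfrak q_2$, and is unramified elsewhere. Let $U\subset G(\A_{F^+,f})$ be maximal compact, and hyperspecial where possible. The characters $\chi_j$, viewed on the residue fields of the two local division algebras, give a character $\chi$ of $U$. Let $M$ be the module of $\Z[\chi]$-valued functions on $G(F^+)\backslash G(\A_{F^+,f})$ transforming under $U$ by $\chi$. Let $\mathbb T$ be the reduced $\Z[\chi]$-algebra generated by the unramified Hecke operators at split places. By base change and descent for $G$ (\cite[VI.2]{HT}, \cite[\S3.3]{CHT}), the eigensystems in $M\otimes_{\Z[\chi]}\C$ are those of the members of $\mathcal S$.

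By Lemma~\ref{le:cong}, the good components of $\Spec\mathbb T$ do not meet the others. So the projector $e$ onto the good eigensystems belongs to $\mathbb T$, and preserves $M$. We show that $e$ is $0$ or $1$.

For $w\in\mathcal W$, let $g_w=\diag(\varpi_w,1,\dots,1)$. Suppose $\gamma\in G(F^+)$ lies in a conjugate of $Ug_wUg_w^{-1}U$. Its characteristic polynomial is one of those in Step 3, so $\mathfrak q_1$ splits completely in $F(\gamma)$. But $F(\gamma)\otimes_FF_{\mathfrak q_1}$ lies in a division algebra. So $\gamma$ is central and a unit, whence $\gamma=\pm1$.

Since $\chi(-1)=1$, this has two consequences. First, $M$ has an orthonormal basis indexed by $X=G(F^+)\backslash G(\A_{F^+,f})/U$. Second, the neighbours of a point of $X$ under $Ug_wU$ are distinct, so the corresponding matrix entries of the Hecke operator $[Ug_wU]$ are roots of unity.

In every complex embedding, $e$ is an orthogonal projector. Its diagonal entries are thus algebraic integers with all conjugates in $[0,1]$, so they are $0$ or $1$. Hence $e$ is multiplication by the characteristic function of a subset of $X$. As $e$ commutes with $[Ug_wU]$, the preimage of this subset in $G(\A_{F^+,f})$ is stable under $G(F^+_w)$ for all $w\in\mathcal W$. By strong approximation and the choice of $\mathcal W$, it is empty or everything. Since $\Pi_2$ is good, so is $\Pi_1$. This proves Proposition~\ref{pr:bc}.

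\section{Proof of Proposition~\ref{pr:conv}}

If $\pi$ were automorphic, a certain Fourier series built from its Whittaker functions would be a sum of point masses at rational points, by Poisson summation. We deduce this property from the functional equations, and then show that the mass at the origin is an automorphic function.

\subsection{The zeta integral}

Let $V=W\oplus ke\oplus W^-$ be a hermitian space, with $W,W^-$ isotropic of dimension $m$ and $e$ a unit vector orthogonal to both. Regard $G=U(V)$, $H=U(W\oplus W^-)$ and $L=\GL(W)$ as groups over $\Q$. Let $U$ be the unipotent radical of the stabilizer of $W$ in $G$. Let $P=L(U\cap H)$, with modulus character $\delta$, and let $K_H$ be a good maximal compact subgroup of $H(\A)$. For $u\in U$ we have $ue=e+x(u)$ with $x(u)\in W$. Fix a nontrivial character $\psi$ of $\A/\Q$. For $y\in W^*=\Hom_k(W,k)$, put $\psi_y(u)=\psi(\tr y(x(u)))$.

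A \emph{section} for $\pi$ is a $K_H$-finite function $f_s$ on $(U\cap H)(\A)\backslash H(\A)$ of the form
\[ f_s(ah)=\delta(a)^{1/2}|\det a|^{s-1/2}\,\mathsf W_{h,s}(a)\qquad(a\in L(\A)), \]
with $\mathsf W_{h,s}$ in the $\psi^{-1}$-Whittaker model of $\pi$. For a Whittaker function $\mathsf W$ of a generic representation $\sigma$ of $G$, let $I(\mathsf W,f_s)=\int_{N_H\backslash H}\mathsf Wf_s$, locally or globally. Here $N_H$ is the standard maximal unipotent subgroup. We use the following local facts, for tempered $\sigma_v$ and $\pi_v$ \cite{GPS,Ta,CW}.
\begin{itemize}
\item The integral converges absolutely for $\Re s\geq1/2$, and does not vanish identically.
\item For unramified data, let the \emph{basic section} be $L(2s,\pi_v,\mathrm{As})$ times the normalized spherical section. Its integral is $L(s,\sigma_v\times\pi_v)$.
\item The normalized intertwining operator takes $f_s$ to a section $f'_{1-s}$ for $\pi_v^{c\vee}$, and takes basic sections to basic sections. One has $I(\mathsf W,f'_{1-s})=\gamma(s,\sigma_v\times\pi_v)I(\mathsf W,f_s)$, up to a fixed power of the central sign of $\sigma_v$ and a factor independent of $\sigma_v$, which we absorb into $f'$. The $\gamma$-factor is that of the base change of $\sigma_v$.
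\end{itemize}

Let $S$ be a finite set of places of $\Q$ containing $\infty$, $2$, $q_0$, the ramified primes of $k$ and $\pi$, and one further prime $v_1$, such that $\OO_k[1/S]$ is principal. Fix a prime $w\notin S$. We write $\|\cdot\|$ for the usual norm on adelic groups, and $C$ for varying exponents depending only on $\pi$ and $w$. We fix a number $\beta$, large in terms of these exponents, and then a number $A$, large in terms of $\beta$.

Let $\Phi_\infty$ be a $K$-finite matrix coefficient of a generic discrete series representation of $G(\R)$. We take its parameter so regular that $\Phi_\infty$ and all its derivatives are $O(\|g\|^{-A})$. Let $\Phi_{q_0}$ be a matrix coefficient of a representation of type $t_0$, truncated to $|\det|=1$. At the other places of $S$, let $\Phi_v$ be the characteristic function of a small compact open subgroup. Write $\Phi_v^\psi$ for the Whittaker transform of $\Phi_v$. At $\infty$ and $q_0$, the transforms of matrix coefficients give the whole Whittaker model. So we can choose these functions, and sections $f_{v,s}$, with
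\begin{equation}\label{eq:nonzero}
I(\Phi_v^\psi,f_{v,s})\not\equiv0\qquad(v\in S).
\end{equation}
At $v_1$ we do this by taking $f'_s$ with compact support in the open cell modulo $P$, and $f_s(1)\neq0$. Outside $S$ we start with basic sections.

We also allow the spherical vector $\xi_0\in\pi^S$ to be replaced by $\xi=\sum c_b\pi(b)\xi_0$, with $b\in L(\A^S)$. This means that we replace the basic section $f_s^S$ by $\sum c_b\,\delta(b)^{-1/2}|\det b|^{1/2-s}f_s^S(\cdot\,b)$.

Let $\alpha(s)\neq0$ be $e^{s^2}$ times an exponential polynomial which cancels the poles in $|\Re s|\leq\beta$ of the sections $f_{v,s}$ and $f'_{v,1-s}$, $v\in S$. Put
\[ f=\int\alpha(s)f_s\,ds,\qquad f'=\int\alpha(1-s)f'_s\,ds,\qquad F=f-f', \]
integrating over any vertical line with $1\leq\Re s\leq\beta$.

Let $\Phi=\Phi_S\Phi^S$, with any $\Phi^S\in C_c^\infty(G(\A^S))$, and let $\varphi(g)=\sum_{\gamma\in G(\Q)}\Phi(\gamma g)$. This is a cusp form. Each of its finitely many generic constituents is tempered, with base change in $\mathcal F$ \cite{Mok}. By the hypothesis of the proposition, $\alpha(s)I(\mathsf W_\varphi,f_s)$ and $\alpha(1-s)I(\mathsf W_\varphi,f'_s)$ are holomorphic and rapidly decreasing for $1/2\leq\Re s\leq\beta$, and are exchanged by $s\mapsto1-s$. Moving both contours to $\Re s=1/2$ gives $I(\mathsf W_\varphi,F)=0$. The same holds for left translates of $\Phi$.

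Let $y_0\in W^*$ be the last coordinate, $L_0$ its stabilizer in $L$, and $N_L=N_H\cap L$. For $y\neq0$, choose $\gamma_y\in L(\Q)$ of polynomial size with $y_0\gamma_y=y$. Put $\mathcal U_F(h)=\sum_{\gamma\in N_L(\Q)\backslash L_0(\Q)}F(\gamma h)$. The gauge estimates for Whittaker functions \cite[\S6]{CPS}, used on the line $\Re s=\beta$, give
\begin{equation}\label{eq:gauge}
\mathcal U_{|F|}(a\kappa)\ll|\det a|^\beta\|a\|^C\qquad(a\in L(\A),\ \kappa\in K_H).
\end{equation}
Now insert the definitions of $\mathsf W_\varphi$ and $\varphi$ into $I(\mathsf W_\varphi,F)=0$, collapse the sum over $N_L(\Q)\backslash L(\Q)$, and unfold over $(LU)(\Q)$. We obtain
\begin{equation}\label{eq:geom}
\sum_{\gamma\in G(\Q)/(LU)(\Q)}T(\gamma)=0,
\end{equation}
where
\[ T(\gamma)=\int_{K_H}\int_{L(\A)}\sum_{y\neq0}\mathcal U_F(\gamma_ya\kappa)\int_{U(\A)}\Phi(\gamma ua\kappa)\,\psi_y(u)^{-1}du\;\delta(a)^{-1}da\,d\kappa. \]
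The estimates leading to \eqref{eq:T} below justify these rearrangements.

\subsection{The main term}

For $g\in L(\A)$ and $h\in H(\Q_S)$, put $\mathcal U(g;h)=\sum_{\gamma\in N_L(\Q)\backslash L_0(\Q)}\int\alpha(s)\mathsf W_{h,s}(\gamma g)\,ds$. Define a distribution on $W\otimes\A^S$ by
\[ \theta_g(\phi)=\sum_{y\neq0}\hat\phi(yg^S)\int_{K_{H,S}}\int_{L(\Q_S)}\mathcal U(\gamma_yg;a\kappa)\int_{U(\Q_S)}\Phi_S(ua\kappa)\,\psi_{yg}(u)^{-1}du\;\delta(a)^{-1}da\,d\kappa. \]
Here we use $\xi_0$. For $g\in L(\Q_S)$, let $\theta_{g,\xi}$ be the same expression formed with $\xi$; it depends only on $\xi$, and linearly. Directly from the definition,
\begin{equation}\label{eq:equiv}
\theta_{\gamma g}=\theta_g\quad(\gamma\in L(\Q)),\qquad \theta_{gb}(\phi)=|\det b|^{-1}\theta_{g,\pi(b)\xi_0}(\phi\circ b^{-1})\quad(b\in L(\A^S)).
\end{equation}

Let $\Sigma$ be $\{w\}$ or $\{w,\ell\}$, with $\ell\notin S\cup\{w\}$. Let $\xi$ be $\xi_0$ or, in the second case, its translate by an element of $L(\Q_\ell)$. Let $M=M_r=\prod_{q\in\Sigma}q^{\lceil r/\log q\rceil}$, with $r$ large, and let $\LL=\OO_k^m\subset W$. For a compact open $B\subset W\otimes\Q_\Sigma$, write $\theta(B)$ for the value of $\theta_{g,\xi}$ on the characteristic function of $B\times\prod_{q\notin S\cup\Sigma}\LL_q$.

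Given $x\in W\otimes\Q_\Sigma$, choose $u_x\in U(\Q_\Sigma)$ with $x(u_x)=x$. Let $\Phi^S$ be the characteristic function of $u_xK(M)$, where $K(M)$ is the principal congruence subgroup. Then $f'$ contributes nothing to $T(1)$, by the choice at $v_1$. If the sections are invariant under $K(M)\cap H$, the integrals outside $S$ are immediate, and for $g=1$ they give
\[ T(1)=\mathrm{vol}\cdot\theta(x+M\LL_\Sigma),\qquad \mathrm{vol}\gg M^{-C}. \]
For general $g\in L(\Q_S)$ the same holds, up to a power of $|\det g|$, on replacing $\Phi_S$ by $\Phi_S(g^{-1}\cdot)$ and $\alpha(s)$ by $\alpha(s)|\det g|^{1/2-s}$. In what follows $x$, $u_x$ and the finite part of $g$ lie in fixed compact sets. All implied constants are then polynomial in $\|g_\infty\|$.

\begin{lem}\label{le:minor}
Suppose that there are no $D\in\Z_{>0}$ and $z\in\LL$, both of size at most $M^{1/30}$, with $Dx-z\in M\LL_\Sigma$. Then $\theta(x+M\LL_\Sigma)\ll M^{-2m-1}$.
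\end{lem}

\begin{proof}
For a $k$-subspace $Z\subset V$ with basis $z_i$, and $h\in G(\A)$, let $\hgt_h(Z)$ be the adelic norm of $h^{-1}(\bigwedge z_i)$. Put $\hgt=\hgt_1$. If $W'$ is a maximal isotropic subspace and $Z=W\cap W'$, the pairing of $W/Z$ with $W'/Z$ is perfect. The product formula for its determinant gives, uniformly in $h$,
\begin{equation}\label{eq:ht}
\hgt_h(W\cap W')^2\ll\hgt_h(W)\hgt_h(W').
\end{equation}

We first bound $T(\gamma)$ when the section is translated by $b\in L(\Q_w)$, where $|\det b|\asymp1$ and $\|b\|$ is at most a small power of $M$. Put $W'=\gamma W$. The cosets with a given $W'$ differ by central elements, whose denominators are bounded by the support of $\Phi$. So $O(\hgt(W')^C)$ of them contribute, and they have representatives of that size. If $W'=W$, the central element is bounded and congruent to $1$ modulo $M$, so only the trivial coset contributes.

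Let $j=\gamma ua\kappa$ lie in the support of $\Phi$. Then $\|ua\|\ll(\|\gamma\|\,\|j_\infty\|)^C$. If $a'$ is the Levi component of $a\kappa b$ in the Iwasawa decomposition, then $|\det a'|^{-1}\asymp\hgt_{jb}(W')$. Since $u_x$ acts trivially on $W$, inequality \eqref{eq:ht} shows that
\[ |\det a'|^{-1}\gg\|j_\infty\|^{-C}R,\qquad R=\max\bigl(\hgt_b(W\cap W'),\ \hgt(W')\|b\|^{-C}\bigr). \]
In the sum over $y$, the denominators are $O((M\|a\|)^C)$, and integration by parts in $u_\infty$ gives convergence at a cost of $\|a\|^C$. Using \eqref{eq:gauge} and the decay of $\Phi_\infty$, we get
\begin{equation}\label{eq:T}
T(\gamma)\ll(M\|b\|\hgt(W'))^C\,R^{-\beta}.
\end{equation}

By a \emph{relation of size $X$} we mean a $k$-affine function $\lambda$ on $W$, with coefficients in $\OO_k$ of size at most $X$, such that $\lambda(x)\equiv0\pmod M$. Let $Z(X)$ be the common kernel of the linear parts of all such relations. The vector $je\in\gamma e+W'$ is orthogonal to $W'$, and at $\Sigma$ it is congruent to $e+x$ modulo $M$, up to a bounded factor. So if $\gamma$ contributes, pairing with a small basis of $W'$ gives relations of size $O(\hgt(W'))$ whose linear parts have common kernel $W\cap W'$.

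Fix an exponent $\kappa_0$, large compared with $C$ and independent of $\beta$. Define $X_0<\dots<X_m=M^{1/(100m)}$ by $X_{i+1}=X_i^{\kappa_0}$. By Cramer's rule and the hypothesis, $Z(X_m)\neq0$. Hence $Z(X_i)=Z(X_{i+1})=Z\neq0$ for some $i$. Every contributing $W'\neq W$ satisfies
\begin{equation}\label{eq:dich}
\hgt(W')\gg X_{i+1}\qquad\text{or}\qquad Z\subset W\cap W'.
\end{equation}

If $Z=W$, only the first case occurs, and we use $b=1$. Otherwise we rewrite $\xi_0$ as follows. Choose $\kappa_w\in L(\Z_w)$ carrying the span of the first $z=\dim Z$ basis vectors to $Z_w$. Let $a$ be diagonal, with $z$ entries $w^{m-z}$ followed by $m-z$ entries $w^{-z}$. Choose $n$ with $w^n\asymp X_i$. The Iwahori--Hecke operator of $a^n$ is invertible. It is a sum of elements $\nu a^n$, with $\nu$ in the unipotent radical defined by $a$. Hence
\[ \xi_0=\sum c_b\pi(b)\xi_0,\qquad b=\kappa_w\nu a^nb_0,\qquad \|b\|,\ \sum|c_b|\ll X_i^C, \]
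with $b_0$ in a fixed finite set. If $Z\subset Z_1\subsetneq W$, then $\nu$ fixes the Pl\"ucker vector of $\kappa_w^{-1}Z_1$, and $a^{-n}$ multiplies it by $w^{-nz(m-\dim Z_1)}$. Thus $\hgt_b(Z_1)\gg X_i$ for each of these $b$.

In both cases of \eqref{eq:dich} we now have $R\gg(X_0\hgt(W'))^{1/(2\kappa_0)}$. Apply \eqref{eq:geom} for each $b$, and sum with the coefficients $c_b$. The main terms add up to $\mathrm{vol}\cdot\theta(x+M\LL_\Sigma)$. As $\beta$ is large, \eqref{eq:T} gives the required bound for the rest.
\end{proof}

\subsection{The automorphic function}

Call $z/D\in W$ \emph{small} if $z\in\LL$ and $D\in\Z_{>0}$ have size at most $M_r^{1/10}$. If a coset of $M_r\LL_\Sigma$ contains no small point, then Lemma~\ref{le:minor} applies to all the cosets of $M_{2r}\LL_\Sigma$ inside it. So $\theta$ is $O(M_r^{-2m-2})$ on that coset. Distinct small points are incongruent modulo the $w$-part of $M_r$. It follows that
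\[ \mu(x)=\lim_{r\to\infty}\theta(x+M_r\LL_\Sigma) \]
exists for every rational $x$, with error $O(M_r^{-2m-2})$ once $x$ is small. It also follows that, for any bounded union $B$ of cosets of $M_r\LL_\Sigma$,
\begin{equation}\label{eq:comb}
\theta(B)=\sum_{x\in B\ \mathrm{small}}\mu(x)+O(M_r^{-2}).
\end{equation}

Define $h(g)=|\det g|\lim_n\theta_g(\phi_n)$, where $\phi_n$ is the characteristic function of $w^n\prod_{q\notin S}\LL_q$. Since $L(\A)=L(\Q)L(\Q_S)L(\hat\Z^S)$, the limit exists, by \eqref{eq:equiv}. Our estimates show that $h$ is a continuous function of moderate growth on $L(\Q)\backslash L(\A)$, invariant under a compact open subgroup.

By \eqref{eq:comb}, the mass $\mu(0)$ is the same for $\Sigma=\{w\}$ and $\Sigma=\{w,\ell\}$, and it can be computed with any lattice in place of $\LL_\ell$. So \eqref{eq:equiv} shows that, for $g\in L(\Q_S)$ and $b\in L(\Q_\ell)$, the number $h(gb)$ is a linear function of $\pi(b)\xi_0$. Thus $h$ is a Hecke eigenfunction with the eigenvalues of $\pi$ outside $S\cup\{w\}$.

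We can arrange that $h\neq0$. Consider the coefficient of $\hat\phi(y_0)$ in $\theta_n$, for $n\in N_L(\A)$. Its Whittaker coefficient is $\int\alpha(s)L^S(2s,\pi,\mathrm{As})\prod_{v\in S}I(\Phi_v^\psi,f_{v,s})\,ds$. By \eqref{eq:nonzero}, this is nonzero after multiplying $\alpha$ by a suitable $X^s$. So, after a left translation of $\Phi_S$, we have $\theta\neq0$ for $g=1$ and $\Sigma=\{w\}$. By \eqref{eq:comb}, $\mu(x)\neq0$ for some rational $x$. Add to $S$ the primes other than $w$ in the denominator of $x$, keeping the same local data. Translating $\Phi_S$ by an element of $U(\Q)$ now moves $x$ to $0$, and then $h(1)\neq0$.

Finally, smooth $h$ at infinity, and take a minimal standard parabolic subgroup along which its constant term is nonzero. A right translate of this constant term is a nonzero cuspidal function on the Levi subgroup, so it pairs nontrivially with some cuspidal representation $\tau_1\otimes\dots\otimes\tau_j$. The pairing is a continuous function on the split centre $\R^j$. The Hecke algebra of the Levi subgroup is finite over that of $L$, so this function is finite under the central translations coming from any two good primes. Those translations are dense. Hence the span of all its translates is finite-dimensional and contains an exponential. Therefore $\pi$ has the Hecke eigenvalues of $\boxplus\,\tau_i|\det|^{s_i}$ for some $s_i$. The summands are unitary because $\pi$ is tempered. This proves Proposition~\ref{pr:conv}.

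\section{Deformations of the induced representation}

From now on $p$, $K$ and $\rb$ are as in the main theorem. Let $\OO$ be the ring of integers of a large finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$.

Modularity is invariant under twisting and under $c$. Twist $\rb$ by a quadratic character ramified at just one of the two places above a new split prime. An inertia element at that place then satisfies
\begin{equation}\label{eq:sign}
(\rb,\rb^c)(g)=(-1,1),\qquad\ep(g)=1.
\end{equation}
Extend $\det\rb$ to an odd character of $G_\Q$, and lift it to a character $\nu$ with $\nu\ep^3$ of finite order. Then $\bar s=\Ind_K^\Q\rb$ takes values in $\GSp_4(\F)$, with multiplier $\bar\nu$. It is irreducible on $G_{\Q(\zeta_p)}$, by \eqref{eq:sign} and because $K\not\subset\Q(\zeta_p)$.

Since $\nu\ep^3$ is even, there is a finite order character $\omega$ of $G_K$ with $\omega\omega^c\nu=\ep^{-3}$. For any symplectic lift $s$ of $\bar s$ with multiplier $\nu$, the representation $r=s|G_K\otimes\omega$ has a symmetric pairing $J$ satisfying
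\begin{equation}\label{eq:pol}
J(r(g)x,r(cgc)y)=\ep(g)^{-3}J(x,y).
\end{equation}
We call such a pair $(r,J)$ \emph{polarized}. In particular $\bar r=(\rb\oplus\rb^c)\otimes\bar\omega$ is polarized, and both summands are isotropic. As a $G_\Q$-module,
\[ \ad\bar r=\Ind_K^\Q\ad\rb\ \oplus\ \bar M\ \oplus\ \bar M. \]
Here $\bar M$ is the twisted tensor induction which restricts to $\rb\otimes\rb^c\otimes\bar\nu^{-1}$ and on which $c$ has a one-dimensional fixed space. It is orthogonally self-dual.

By Dickson's theorem and Goursat's lemma, the joint projective image of $\rb$ and $\rb^c$ has abelianization killed by $2$. Together with \eqref{eq:sign}, this gives elements $g_0\in G_{K(\zeta_{p^\infty})}$ and $g_1\in G_K$ such that
\begin{equation}\label{eq:elts}
\bar r(g_0)\text{ has four distinct eigenvalues},\qquad \bar r(g_1)\text{ is scalar and }\bar\ep(g_1)\neq1.
\end{equation}
Let $L$ be the extension of $K(\zeta_p)$ cut out by $\ad\bar r$. The central elements in \eqref{eq:sign} and \eqref{eq:elts} show that restriction to $G_{L(\zeta_{p^n})}$ is injective on $H^1$ with coefficients in $\bar M$, $\bar M(1)$ or $\ad\rb(1)$.

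Let $S$ be a finite set of primes containing $p$ and those at which $K$, $\rb$, $\nu$ or $\omega$ ramifies.

\subsection{Local lifts}

\begin{lem}\label{le:local}
There are lifts $\rho_v$ of $\rb|G_{K_v}$ with determinant $\nu$, for $v$ above $S$, such that
\begin{itemize}
\item for $v|p$, the lifts are potentially diagonalizable, with Hodge--Tate weights $\{0,3\}$ at one embedding of $K$ and $\{1,2\}$ at the other;
\item the Weil--Deligne representation of $\rho_v\oplus\rho_{v^c}^c$ is generic, that is, it has no nonzero map to its Tate twist.
\end{itemize}
\end{lem}

\begin{proof}
Let $v|p$. If $\rb|G_{K_v}$ is irreducible, it is induced from a character. Lift that character with the required weights, and twist to correct the determinant.

Otherwise, lift the two diagonal characters to de Rham characters $\chi_1$ and $\nu/\chi_1$, giving the subrepresentation $\chi_1$ the smaller weights. Arrange that $\chi=\chi_1^2\nu^{-1}\ep^{-1}$ is ramified. Every extension of these characters is then potentially crystalline, and so potentially diagonalizable \cite[Lemma 1.4.3]{BLGGT}. If $\bar\chi\neq1$, the residual extension class lifts. If $\bar\chi=1$, it lifts when it is orthogonal to the leading term $u\in H^1(K_v,\F)$ of $\chi-1$. By enlarging $\OO$ and making an unramified twist of $\chi_1$, we can make $u$ span any line in a certain plane containing the unramified line. One such line is orthogonal to the class.

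For $v\nmid p$, the lifting ring with fixed determinant is $\OO$-flat, and its generic points in the above sense are dense \cite{Sh}. In all cases, the Weil--Deligne representation of $\rho_v$ is either pure or a sum of two characters. In the latter case a small deformation moves its Frobenius eigenvalues, which gives the second condition.
\end{proof}

For $\ell\in S$, these lifts give a local lift $M$ of $\bar M$. Let $L_\ell\subset H^1(\Q_\ell,\bar M)$ be the reduction of the group of classes in $H^1(\Q_\ell,M)$ which lie rationally in $H^1_f$. Use the unramified condition outside $S$. Then $\dim L_\ell-h^0(\Q_\ell,\bar M)$ is $0$ for $\ell\neq p$. It is $2$ for $\ell=p$, since $M$ has Hodge--Tate weights $\pm1,\pm2$. By the Greenberg--Wiles formula, the Selmer group and its dual satisfy
\[ \dim\mathrm{Sel}(\bar M)-\dim\mathrm{Sel}^\perp(\bar M(1))=2-1=1. \]

\subsection{Auxiliary primes}

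The next lemma is a variant of the transverse conditions of Mazur and Rubin \cite{MR}.

\begin{lem}\label{le:selmer}
After adding primes to $S$, with lifts as in Lemma~\ref{le:local}, we may assume that $\dim\mathrm{Sel}(\bar M)=1$.
\end{lem}

\begin{proof}
Suppose the dimension is larger, and take nonzero classes $\phi\in\mathrm{Sel}$ and $\phi'\in\mathrm{Sel}^\perp$. Choose $\sigma\in G_L$ at which both are nonzero, and a prime $q\notin S$ with Frobenius $\sigma$. Let $\tau$ generate tame inertia at $q$.

Let $H_1,H_2$ run over the conjugates of $\diag(1,-1)$. The projectors $A=(1+H_1\otimes H_2)/2$ span the self-adjoint operators on $\bar M$. So we can choose $H_1,H_2$ with $\langle A\phi(\sigma),\phi'(\sigma)\rangle\neq0$. For $\lambda\in\F$, impose at $q$ the condition $z(\tau)=\lambda Az(\sigma)$ on a class $z$. The resulting Selmer group is the kernel of $z\mapsto z(\tau)-\lambda Az(\sigma)$ on the Selmer group with no condition at $q$. For $\lambda=0$ the kernel contains $\phi$. By reciprocity the image is then orthogonal to $\phi'(\sigma)$, so it does not contain $A\phi(\sigma)$. Hence the kernel is smaller for all but finitely many $\lambda$. Fix such a $\lambda\neq0$, enlarging $\F$ if necessary.

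At the two places above $q$, take the lifts $\nu^{1/2}(\chi_i\oplus\chi_i^{-1})$, diagonal in eigenbases of $H_i$, with $\bar\chi_i=1$. Choose $\chi_1/\chi_2$ unramified and nontrivial, $\chi_1\chi_2(\tau)=\zeta_p$, and $\chi_1\chi_2(\sigma)=1+(\zeta_p-1)/\tilde\lambda$ for a general lift $\tilde\lambda$ of $\lambda$. For such a character $\chi$, the image of $H^1(\Q_q,\OO(\chi))$ in $H^1(\Q_q,\F)$ is spanned by the leading term of $\chi-1$. So $L_q$ is the condition just considered. Now repeat.
\end{proof}

Next choose Taylor--Wiles primes. By \eqref{eq:elts} and the usual Chebotarev argument, there is an $h\geq2$ and, for each $n$, a set $Q_n$ of $h$ primes $q\equiv1\pmod{p^n}$, split in $K$, such that
\begin{itemize}
\item $\bar r(\Frob_v)$ has four distinct eigenvalues for $v$ above $Q_n$;
\item no nonzero class in $H^1(G_{K,S},\ad\rb(1))$ vanishes at all places above $Q_n$.
\end{itemize}
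The module $\bar M$ has no local cohomology at these primes. Fix a place $v$ above each $q\in Q_n$, and number the eigenvalues so that $\alpha_1,\alpha_2$ belong to the first summand of $\bar r$. Any lift of $\bar r$ is a sum of four characters at $v$. Write $\delta_{q,1},\dots,\delta_{q,4}$ for their values on a generator of tame inertia. Let $\Lambda$ be the power series ring over $\OO$ in the $4h$ variables $\delta_{q,i}-1$.

By Poitou--Tate duality, a class in $H^2(G_{K,S\cup Q_n},\ad\rb)$ which is locally trivial is zero, and $H^1(G_{K,S\cup Q_n},\ad\rb)$ surjects onto $\bigoplus_{v|S}H^1(K_v,\ad\rb)$. There are no local obstructions at $Q_n$ modulo $\varpi^n$. Lifting step by step, as in \cite{Ra}, we obtain
\[ \rho_n:G_{K,S\cup Q_n}\to\GL_2(\OO/\varpi^n) \]
with determinant $\nu$, which agrees with the deformation $\rho_v$ at each $v$ above $S$. In the same way, any first-order deformations of the $\rho_v$, with no condition on the determinant, extend to one of $\rho_n$.

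\subsection{The global construction}

Fix a finite set $\mathcal T$ of inertial types above $p$, containing those of $(\rho_v\oplus\rho^c_{v^c})\otimes\omega$. It will be specified in Section 5. Consider polarized lifts $(r,J)$ of $\bar r$ which are unramified outside $S\cup Q_n$, and which above $p$ lie on the potentially semistable lifting rings \cite{Ki} with weights $0,1,2,3$ and type in $\mathcal T$.

We rigidify these lifts. Choose a basis in which $\bar r$ has blocks $\{1,2\}$ and $\{3,4\}$ and $\bar r(g_0)$ is diagonal. Choose $g',g''$ with $\bar r(g')_{12}=\bar r(g'')_{34}=1$. Require that $r(g_0)$ be diagonal, that $r(g')_{12}=r(g'')_{34}=1$, and that one unit entry of $J$ take a fixed value. Let $R_n$ be the resulting universal ring, a $\Lambda$-algebra.

Every polarized lift is conjugate to a rigidified one, uniquely up to the torus $\diag(z,z,z^{-1},z^{-1})$. The ring $R_n$ is topologically generated by the entries of $r$, because $\bar r$ has only one symmetric pairing \eqref{eq:pol} up to scalars. The torus grades $R_n$: the diagonal blocks have degree $0$, the upper block degree $1$, and the lower block degree $-1$. Let $P_n$ be the part of degree $0$. It is topologically generated by traces. Indeed, the diagonal idempotents are polynomials in $r(g_0)$ over the ring of traces, so this ring contains every product of entries around a cycle of indices.

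We pass to the limit in $n$ along a nonprincipal ultrafilter. The $R_n$ are graded quotients of one power series ring. Taking limits modulo each power of its maximal ideal gives a ring $R_\infty$, whose part $P$ of degree $0$ is noetherian. The group $\prod_nG_K$ has a representation $r$ over $R_\infty$. The representations $(\rho_n\oplus\rho_n^c)\otimes\omega$ define an $\OO$-point $x$ of $R_\infty$, fixed by the torus. We regard $x$ as a closed point of the generic fibre. (For the use of patched rings at a point of characteristic zero, compare \cite{Th26}.)

\begin{lem}\label{le:tangent}
The parts of degree $0$, $1$, $-1$ of the cotangent space of $R_\infty[1/p]$ at $x$ have dimensions at most $4h-1$, $1$, $1$.
\end{lem}

\begin{proof}
After scaling, a tangent vector gives an element of the $\OO$-module
\[ Z=\varprojlim_j\ \lim_n\ H^1(G_{\Q,S\cup Q_n},\ad r_n/\varpi^j),\qquad r_n=(\rho_n\oplus\rho_n^c)\otimes\omega. \]
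The rigidification makes this assignment injective. Since $H^0(\Q,\ad\bar r)=0$, the module $Z$ is free, and $Z/\varpi$ injects into the limit of the residual cohomology groups. The restrictions of a tangent vector to the places of $S$ lie rationally in $H^1_g$, which equals $H^1_f$ by genericity. This condition cuts out a saturated submodule of $Z$. So each dimension is at most that of the corresponding residual Selmer group, with no condition at $Q_n$.

In degrees $\pm1$ this is $1$, by Lemma~\ref{le:selmer}. In degree $0$ we have a Selmer group for $\ad\rb$ over $K$, whose dual vanishes by the choice of $Q_n$. Its dimension is $1-4+2+4h$, the terms coming from global invariants, the infinite place, the places above $p$, and $Q_n$.
\end{proof}

For $\ell\in S$, fix a component of the $\GSp_4$-valued lifting ring of $\bar s|G_{\Q_\ell}$, with multiplier $\nu$, containing the lift induced from the $\rho_v$. At $p$ we use the potentially crystalline ring. Call a lift of $\bar s$ \emph{allowed at level $n$} if it lies on these components and is unramified outside $S\cup Q_n$. An allowed lift over $\bar\Z_p$ is odd, regular and potentially diagonalizable. As $p\geq11$, it is automorphic over some totally real Galois field over which it remains irreducible \cite[Corollary 4.5.2]{BLGGT}. By Theorem~\ref{th:desc}, \emph{every allowed lift over $\bar\Z_p$ is automorphic over $\Q$}.

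\begin{prop}\label{pr:approx}
Let $\mathcal Y$ be the set of $\bar\Z_p$-points $y$ of $P$ of the form $\lim y_n$, where $y_n$ comes from an allowed lift at level $n$ and the $y_n$ all lie over one finite order character of $\Lambda$. Then $x$ is in the Zariski closure of $\mathcal Y$.
\end{prop}

\begin{proof}
Let $R_n^{sp}$ be the deformation ring of allowed lifts, and $R^{sp}_\infty$ the limit. We have a map $P\to R_\infty^{sp}$, and $x$ factors through it, by means of the $\Ind\rho_n$. The ring $\Lambda$ acts through its quotient $\Lambda'$ in $2h$ variables, defined by $\delta_{q,1}\delta_{q,2}=\delta_{q,3}\delta_{q,4}=1$.

The allowed deformation ring with $Q_n$ empty is finite over $\OO$. Indeed, over a suitable CM field the residual representation has an automorphic lift on the corresponding components for $\GL_4$ \cite[Theorems 4.3.1 and 4.5.1]{BLGGT}. The deformation ring over that field is finite over $\OO$ \cite[Theorem 2.3.2]{BLGGT}, and ours is finite over it by the argument of \cite[Lemma 1.2.3]{BLGGT}. So $R_\infty^{sp}$ is finite over $\Lambda'$.

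Since $\bar s$ is odd, the standard presentation of a global deformation ring over the local ones \cite[\S4.2]{BG} has the form
\[ R_n^{sp}=B/\bigl(f_1^{(n)},\dots,f_a^{(n)},\ (\delta^{(n)}_{q,i})^{q-1}-1\bigr)\qquad(q\in Q_n,\ i=1,3). \]
Here $B$ is $\OO$-flat and equidimensional of dimension $1+a+2h$, and we may take $B$ and $a$ independent of $n$. In the limit, $R^{sp}_\infty=B/(f_1,\dots,f_a)$. Every component of this ring has dimension at least $1+2h$, and therefore dominates $\Lambda'$. So the points $y$ lying over finite order characters $\chi$ are Zariski dense.

Such a $y$ is a zero of the system $\mathbf f=(f,\delta-\chi(\delta))$, which with $\varpi$ is a system of parameters of $B$. The system $(f^{(n)},\delta^{(n)}-\chi(\delta))$ tends to $\mathbf f$. It therefore generates the same ideal as some $\mathbf f+\varpi^j\mathbf f'$, where $j\to\infty$ with $n$. The ring $B[[z]]/(\mathbf f+z\mathbf f')$ is finite of bounded degree over $\OO[[z]]$, and all its components dominate. By continuity of roots, it has points $y_n$ at $z=\varpi^j$ which tend to $y$. These are points of $R_n^{sp}$.
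\end{proof}

\section{Modularity}

\begin{thm}\label{th:main}
Let $p\geq11$ and let $K\neq\Q(\sqrt{-p})$ be imaginary quadratic. Let $\rb:G_K\to\GL_2(\bar\F_p)$ be continuous, with image containing a conjugate of $\SL_2(\F_p)$ and with determinant extending to $G_\Q$. Then $\rb$ is modular.
\end{thm}

We assume throughout this section that $\rb$ is not modular, and derive a contradiction. An irreducible representation can occur only in $H^1$ or $H^2$ of $Y_U$, and these are exchanged by Poincar\'e duality. As $\rb^\vee$ is a twist of $\rb$, no twist of $\rb$ or $\rb^c$ occurs in any degree.

\subsection{The cohomology of $U(2,2)$}

Let $G$ be the quasi-split unitary group in four variables for $K/\Q$. In the local correspondence for $G$, inertial types are constant on Bernstein components, and each type arises from finitely many components \cite{Mok,Moe}. Choose a small principal congruence subgroup $U_S\subset G(\Q_S)$ which has fixed vectors in every representation with the inertial type of $s|G_K\otimes\omega$, for $s$ an allowed lift. Let $\mathcal T$ consist of the types above $p$ of all representations with $U_S$-fixed vectors. Let $\HH$ be the Hecke algebra of $(G(\Q_S),U_S)$ over $\OO$.

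Let $X_n$ be the locally symmetric space of $G$ with level $U_S$ at $S$ and hyperspecial level outside $S\cup Q_n$. At $q\in Q_n$, we use the kernel of the map from the Iwahori subgroup to the maximal $p$-quotient of $(\F_q^\times)^4$. Let $\Delta_n$ be the product of these quotients. Consider the algebra generated by the spherical Hecke operators at split primes and the usual torus operators at $Q_n$. Let $\m$ be its maximal ideal attached to $\bar r$ and to the orderings $(\alpha_1,\alpha_3,\alpha_4,\alpha_2)$. Put $H_n=H^4(X_n,\OO)_\m$.

\begin{lem}\label{le:free}
We have $H^i_c(X_n,\F)_\m=H^i(X_n,\F)_\m$, and this vanishes for $i\neq4$. The module $H_n$ is free over $\OO[\Delta_n]$, of bounded rank, and $P_n$ acts on it through the Hecke algebra.
\end{lem}

\begin{proof}
An eigensystem in the cohomology of the Borel--Serre boundary is induced from the mod $p$ cohomology of a proper Levi subgroup, at some level \cite[\S2.4]{ACC}. If that subgroup has a factor $\GL_1(K)$, then each $\bar r(g)$ has an eigenvalue given by one fixed character of $G_K$. This is false, since $-1$ lies in the commutator subgroup of the image. If it is $\GL_2(K)$, then \cite{Sch} gives $\bar r\cong\bar\sigma\oplus\bar\sigma^{c\vee}\bar\ep^{-3}$, with $\bar\sigma$ occurring in the cohomology of some $Y_U$. This contradicts our assumption. So the boundary cohomology vanishes at $\m$.

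Take a split prime $\ell$ with Frobenius $g_1$. No ratio of two eigenvalues of $\bar r(g_1)$ equals $\ell$. By \cite[Theorem 1.3]{Ko}, which extends \cite{CS}, the localized $H^i$ vanishes for $i<4$ and the localized $H^i_c$ vanishes for $i>4$. The cohomology is computed by a perfect complex of $\OO[\Delta_n]$-modules, so $H_n$ is free.

The space $H_n[1/p]$ consists of interior classes, and so comes from the discrete spectrum. By \eqref{eq:sign}, the two constituents of $\bar r$ are not cyclotomic twists of each other. So every Arthur parameter which occurs is a single RACSDC representation of $\GL_4(\A_K)$. Its Galois representation is polarized \cite{BC2}. Diagonalizing $r(g_0)$ and rescaling the basis makes it a rigidified lift of $\bar r$, and by local-global compatibility it is a point of $R_n$. Since $P_n$ is generated by traces, it acts. Finally, each local component at $Q_n$ is a principal series and contributes a line to $H_n$. It is unramified when $\Delta_n$ acts trivially. So the rank does not depend on $n$.
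\end{proof}

Let $H$ be the limit of the $H_n$. It is a $P\otimes\HH$-module, finite and free over $\Lambda$.

\begin{lem}\label{le:regular}
The point $x$ lies in the support of $H$. The local ring $P_x$ is regular of dimension $4h$, and $H_x$ is torsion-free. There is an element $t$, part of a regular system of parameters, such that $r$ is conjugate to a representation over $P_x$ whose upper block entries generate the unit ideal and whose lower block entries generate $(t)$.
\end{lem}

\begin{proof}
An allowed lift $s$ is automorphic. Its base change to $K$ is cuspidal, since otherwise $\rb$ would come from a cohomological cusp form on $\GL_2(K)$. So $s|G_K\otimes\omega$ comes from a RACSDC representation of weight zero. By \cite[Theorem 2.5.2]{Mok}, every member of the corresponding packet for $G$ is automorphic, with multiplicity one. These members are tempered, hence cuspidal, so the eigensystem occurs in $H_n[1/p]$. Passing to the limit, $\mathcal Y$ lies in the support of $H$. By Proposition~\ref{pr:approx}, so does $x$.

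As $H$ is free over $\Lambda$, all its associated primes have dimension $4h+1$. Thus $\dim P_x\geq4h$. By Lemma~\ref{le:tangent}, the parts of $R_\infty$ of degree $\pm1$ are generated at $x$ by single elements $z_\pm$. By the same lemma, the maximal ideal of $P_x$ is generated by $t=z_+z_-$ and $4h-1$ other elements. So $P_x$ is regular of dimension $4h$. Conjugating by $\diag(1,1,z_+,z_+)$ gives the last assertion.
\end{proof}

Let $D$ be the discrete valuation ring obtained by localizing $P_x$ at $(t)$, and put $H_D=H\otimes_PD$. Near $x$, the divisor $t=0$ is the locus where $r$ is reducible. Modulo $t$, the representation $r$ is an extension of two-dimensional representations, with sub $\rho_1$ and quotient $\rho_2$. It does not split, since a splitting would be by eigenspaces of $r(g_0)$.

\subsection{Galois action and duality}

The space $X_n$ is the Shimura variety of $GU(2,2)$ whose level is generated by our level and the elements $\diag(a,a,1,1)$, $a\in\hat\Z^\times$. So $G_K$ acts on $H_n$. The Eichler--Shimura relation at split primes \cite{We,Wu} and Chebotarev's theorem show that, on each eigenspace, $g\in G_K$ is annihilated by the characteristic polynomial of a twist of $\wedge^2r(g)$. The twist is a power of $\ep$ times a character obtained by class field theory from the central character on $GU(2,2)$. (Conventions about duals do not matter, as $\wedge^2r^\vee=\wedge^2r\otimes\det r^{-1}$.) We remove the twist by composing the Galois action with the action of the centre.

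Let $\Gamma_0\subset G_K$ be the subgroup fixing the maximal abelian extension of $K$ unramified outside $S$. It fixes the components of the Shimura varieties of level supported at $S$, and the central elements just used are trivial at $S$. So the modified action of $\Gamma_0$ commutes with $\HH$ and preserves the Poincar\'e pairing. In the limit, $\Gamma=\prod_n\Gamma_0$ acts on $H$, and each $g\in\Gamma$ is annihilated by the characteristic polynomial of $\wedge^2r(g)$.

The prime $(t)$ lies over a prime of $\Lambda$ of height one, and $h\geq2$. So for one of the Taylor--Wiles primes the elements $\delta_i=\delta_{q,i}$, $1\leq i\leq4$, are multiplicatively independent modulo $t$. Let $\gamma\in\Gamma$ be the corresponding generator of inertia. Choose a basis $e_1,\dots,e_4$ of $D^4$ with $r(\gamma)e_i=\delta_ie_i$. The image of $\Gamma$ under $(\rho_1,\rho_2)$ is Zariski dense in $\GL_2\times\GL_2$, since its closure contains a maximal torus and neither projection is solvable. In particular $\Hom_\Gamma(\rho_2,\rho_1)=0$, so $r$ modulo $t$ remains nonsplit on the normal subgroup $\Gamma$. The same applies to the opposite extension, obtained by conjugating by $\diag(t,t,1,1)$.

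\begin{lem}\label{le:isotypic}
Over the fraction field of $D$, the $\Gamma$-module $H_D$ is a direct sum of copies of $\wedge^2r$.
\end{lem}

\begin{proof}
We follow an idea of Nekov\'a\v r \cite{Ne}. The Zariski closure of $r(\Gamma)$ contains the diagonal torus, and is irreducible by the preceding remarks. Reduction modulo $t$ shows that it does not permute transitively a set of complementary coordinate subspaces. So it is $\GL_4$.

Let $\mathbf G$ be the closure of the image of $\Gamma$ acting on $r\oplus H_D$, over an algebraic closure. The Eichler--Shimura relation holds on $\mathbf G$. So the kernel $\mathbf N$ of $\mathbf G\to\GL_4$ is unipotent, and $\mathbf G=\GL_4\ltimes\mathbf N$. The weights of $\GL_4$ on $H_D$ are weights of $\wedge^2$, which is minuscule. So $H_D$ is a sum of copies of $\wedge^2$ under $\GL_4$, and the centre acts trivially on $\mathrm{Lie}\,\mathbf N$. If $\mathbf N\neq1$, the torus then centralizes some $u\neq1$ in $\mathbf N$. For a general element $a$ of the torus, $au$ is not semisimple, yet it is annihilated by a separable polynomial. Hence $\mathbf N=1$.
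\end{proof}

Write $H_D=\bigoplus_{i<j}H_{ij}$, where $\gamma$ acts on $H_{ij}$ by $\delta_i\delta_j$. Each summand is a $D\otimes\HH$-module.

We now construct a pairing. Put $\vartheta=\omega/\omega^c$, and note that $r\cong r^\vee\ep^{-3}\vartheta$ for $\bar r$ and at $x$. By Lemma~\ref{le:free}, Poincar\'e duality pairs $H_n$ perfectly with the localization of $H^4(X_n,\OO)$ at the transpose of $\m$. We identify the latter with $H_n$ in two steps. First, multiply by the character of $G(\A)$ corresponding to $\vartheta\circ\det$. Second, at each $q\in Q_n$, apply the invertible Hecke operator of the longest Weyl element, or its inverse. This carries the transposed torus operators to the torus operators in the reverse order.

The result is a perfect $\Gamma_0$-invariant pairing on $H_n$. Summing over $\Delta_n$ and passing to the limit gives a perfect $\Gamma$-invariant sesquilinear pairing
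\[ H\times H\to\Lambda. \]
Adjunction acts on the image of $P$ in $\mathrm{End}(H)$ by the involution $\iota$ corresponding to $r\mapsto r^\vee\ep^{-3}\vartheta$. By our choice of ordering, $\iota(\delta_1)=\delta_2^{-1}$ and $\iota(\delta_3)=\delta_4^{-1}$. The involution fixes $x$ and preserves reducibility, so it preserves the prime $(t)$.

Complete $\Lambda$ at the prime below $(t)$. The completion of $H_D$ is then a direct summand of that of $H$, and the pairing is perfect on it. Invariance under $\gamma$ shows that, after completion,
\begin{equation}\label{eq:dual}
H_{12}\text{ is dual to itself, and }H_{13}\text{ is dual to }H_{24}.
\end{equation}

\subsection{Multiplicity one}

\begin{lem}\label{le:mult}
The $D\otimes\HH$-module $H_{24}/tH_{24}$ is irreducible.
\end{lem}

\begin{proof}
Let $\mathbf T$ be the torus of unramified twists of the indecomposable summands of the Frobenius-semisimple Weil--Deligne representations of the $\rho_v\otimes\omega$, for $v$ above $S$. For $b\in\mathbf T$, let $\phi_b$ be the twisted parameter. Let $\pi_b$ be the corresponding parabolically induced representation of $G(\Q_S)$, whose parameter is $\phi_b\oplus\phi_b^{c\vee}\ep^{-3}$. On a dense open set $\mathbf T^\circ$, the summands of this parameter have no irreducible constituents in common, even after a Tate twist by $\pm1$, and $\pi_b$ is irreducible and is the only member of its packet. Such a parameter deforms only by unramified twists of its summands. So in any family of polarized representations, having a parameter of this form with $b\in\mathbf T^\circ$ is an open condition, and $b$ varies continuously. At $p$ we use the family of Weil--Deligne representations of \cite{Ki}.

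We saw that all first-order deformations of the $\rho_v$ extend to reducible deformations of $x$. The divisor $t=0$ is smooth at $x$. So at its generic point the local parameters are those of a generic point $b$ of $\mathbf T$. The open condition therefore holds on $\Spec D$. We claim that
\begin{equation}\label{eq:trace}
\tr(T\mid H_D)=6\tr(T\mid\pi_b^{U_S})\qquad(T\in\HH).
\end{equation}

Let $\mathcal C$ be the component of $\Spec P$ through $x$. It is finite and surjective over $\Spec\Lambda$, and $P$ is reduced at its generic point. It suffices to prove \eqref{eq:trace} at the points $y\in\mathcal C$ which lie over a finite order character $\chi$, at which $P$ is \'etale over $\Lambda$, and at which the open condition holds. These are Zariski dense.

The fibre of $H$ at such a $y$ is the limit of the sums of the eigenspaces in $(H_n\otimes_{\Lambda,\chi}\bar\Z_p)[1/p]$ for the eigensystems tending to $y$. There is just one such eigensystem $y_n$. Indeed, $y$ is a zero with nonzero Jacobian of a square system of relations of $P\otimes_{\Lambda,\chi}\bar\Z_p$. These relations are limits of relations of the rings $P_n$, so Hensel's lemma gives uniqueness. The parameter of $y_n$ at $S$ is given by a point $b_n\in\mathbf T^\circ$ tending to $b(y)$. The archimedean packet consists of six discrete series representations, each contributing a line to $H^4$. By multiplicity one, the eigenspace is the sum of six copies of $\pi_{b_n}^{U_S}$. This proves \eqref{eq:trace}.

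By Lemma~\ref{le:isotypic}, the six modules $H_{ij}$ have the same character. So $H_{24}/tH_{24}$ has the character of $\pi_b^{U_S}$ for generic $b$, which is absolutely irreducible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\mathcal A$ be the image of $D[\Gamma]$ in $\mathrm{End}(\wedge^2D^4)$. By Lemma~\ref{le:isotypic}, it acts faithfully on $H_D$, commuting with $\HH$. It is stable under adjunction, which sends $ag$ to $\iota(a)g^{-1}$. It contains the projectors onto the lines $e_i\wedge e_j$, since these are polynomials in $\gamma$. Hence $\mathcal A$ is the direct sum of its matrix entries $\mathcal A_{ij,kl}$. Each of these is an ideal of $D$ times a matrix unit, and maps $H_{kl}$ to $H_{ij}$.

Modulo $t$, the representation $\wedge^2r$ has constituents $\det\rho_1$, $\rho_1\otimes\rho_2$ and $\det\rho_2$. The middle one is absolutely irreducible, so $\mathcal A_{24,13}$ and $\mathcal A_{13,24}$ are unit ideals. The extension of $\rho_1\otimes\rho_2$ by $\det\rho_1$ has the same class as $r$ modulo $t$, so it is nonsplit. Therefore $\mathcal A_{12,13}$ is the unit ideal. The same argument, after conjugation by $\diag(t,t,1,1)$, gives $\mathcal A_{24,12}=(t)$.

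Let $u$ generate $\mathcal A_{12,13}$. By \eqref{eq:dual}, its adjoint $u^*$ generates $\mathcal A_{24,12}$. We have injective maps of $D\otimes\HH$-modules
\[ H_{13}\xrightarrow{\ u\ }H_{12}\xrightarrow{\ u^*\ }H_{24}, \]
and the image of their composite is $tH_{24}$. By Lemma~\ref{le:mult}, exactly one of $u$ and $u^*$ is an isomorphism. But they are transposes of each other under a perfect pairing, so one is an isomorphism if and only if the other is. This contradiction shows that $\rb$ is modular.
\end{proof}

The corollary in the introduction follows, since $\SL_2(\F_p)$ is perfect and so remains in the image after restriction to $G_K$.

\end{document}
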